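\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\setenumerate{label=\rm(\roman*),leftmargin=*}

\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\1{\mathbf{1}}
\DeclareMathOperator\Lip{Lip}
\DeclareMathOperator\dist{dist}
\newcommand{\spr}[2]{\langle#1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\title{PI unrectifiable spaces and differentiability of Lipschitz maps:
critical dimensions and critical targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We find sharp conditions under which almost everywhere differentiability of
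Lipschitz maps into one given Banach space $Y$ forces a metric measure space
to be PI rectifiable, i.e.\ to consist of countably many subsets of doubling
spaces with a Poincar\'e inequality. For Ahlfors $Q$-regular spaces this
happens precisely when $Q\le2$ if $Y=\R$, when $Q\le\max(2,p)$ if $Y=\ell_p$
with $1<p<\infty$, and when $Q\le3$ if $Y=\ell_1$. For spaces with
one-dimensional charts it happens precisely when $Y$ is not superreflexive.
If $Y$ is a Banach lattice with the Radon--Nikod\'ym property, it happens for
all spaces precisely when $Y$ does not have finite cotype.
\end{abstract}

\section{Introduction and main results}

The study of Rademacher's theorem on metric measure spaces goes back to
Cheeger~\cite{Ch}, who proved it for \emph{PI spaces}, complete metric spaces
with a doubling measure that support a Poincar\'e inequality. Cheeger and
Kleiner~\cite{CK} extended this to maps into Banach spaces with the
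Radon--Nikod\'ym property (RNP). The spaces in which Cheeger's conclusion holds
have since been studied in their own right; see \cite{BS,Ba,CKS} and, for
recent developments, \cite{BES,CES}. A basic question about them,
\cite[Question~1.17]{CKS}, was whether they are all assembled from pieces of
PI spaces.

The answer turned out to depend on the target. Bate and Li~\cite{BL} and
Eriksson-Bique~\cite{EB} showed that it is positive if differentiability is
assumed for all targets with the RNP. Schioppa~\cite{Sc} showed that it is
negative for the targets $\R$ and $\ell_2$, and asked about the position of
$\ell_1$. Bate and Wald~\cite{BW} found counterexamples of every Ahlfors
dimension greater than two, and counterexamples for every superreflexive
target. They also proved that on their spaces differentiability fails for
every other target.

This leaves two problems, which are our subject here. Can a counterexample
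have dimension two or less? And, as asked in \cite{BW}, for which targets
does a counterexample exist? We settle the first for Ahlfors regular spaces.
We settle the second for Banach lattices and, when the charts are
one-dimensional, for all Banach spaces. The positive results are proved in
Section~\ref{proofs} from the lemmas of Section~\ref{lemmas}. The new
counterexamples are in Section~\ref{examples}.

By a metric measure space $(X,d,\mu)$ we mean a complete separable metric space
with a non-zero locally finite Borel measure. Balls $B(x,r)$ are closed, and
Banach spaces are real and non-zero. We write $\Lip(f)$ for the Lipschitz
constant of $f$ and put $\Lip_x(f):=\limsup_{y\to x}\|f(y)-f(x)\|/d(x,y)$, with
the value zero at isolated points.

\begin{dfn}
Given a Lipschitz $\phi:X\to\R^n$, a map $f$ of $X$ to a Banach space $Y$ is
\emph{differentiable} at $x$ if exactly one linear map $Df(x):\R^n\to Y$
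satisfies $\Lip_x(f-Df(x)\circ\phi)=0$. The space $X$ is a
\emph{$Y$-Lipschitz differentiability space}, or \emph{$Y$-LDS}, if there are
countably many \emph{charts} $(U,\phi)$, with the Borel sets $U$ covering
almost all of $X$, such that every Lipschitz $f:X\to Y$ is differentiable with
respect to $\phi$ almost everywhere in $U$. For $Y=\R$ we just say LDS. The
supremum of the dimensions $n$ of the charts of positive measure is the
\emph{analytic dimension} of $X$.
\end{dfn}

\begin{dfn}
A Borel set $E\subset X$ is a \emph{PI piece} if it has a bi-Lipschitz
embedding into a PI space under which the image of $\mu|_E$ is absolutely
continuous. The space $X$ is \emph{PI rectifiable} if countably many PI pieces
cover almost all of it, and \emph{purely PI unrectifiable} if all its PI pieces
are null.
\end{dfn}

In this terminology, the two results from which we start read as follows.

\begin{thm}[see \cite{BL,EB}]\label{T:EB}
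A metric measure space which is a $Z$-LDS for every Banach space $Z$ with the
RNP is PI rectifiable.
\end{thm}

\begin{thm}[see \mbox{\cite[Theorem 1.1]{BW}}]\label{T:BW}
For every $Q>2$ there is a compact, Ahlfors $Q$-regular, purely PI
unrectifiable space of analytic dimension one which is a $Y$-LDS whenever $Y$
is $q$-uniformly convex and $2\le q<Q$.
\end{thm}

Ahlfors $Q$-regularity means that $\mu(B(x,r))$ is comparable to $r^Q$ for
radii up to the diameter of $X$. Our positive results need much less.

\begin{dfn}
We say that $X$ has \emph{growth at most $Q$} if for almost every $x$ there is
$L<\infty$ such that
\[\limsup_{r\searrow0}\frac{\mu(B(x,\lambda r))}{\mu(B(x,r))}\le L\lambda^Q
\quad\text{for every }\lambda\ge1.\]
\end{dfn}

Our first result gives a positive answer to the question of \cite{CKS} in all
the dimensions that Theorem~\ref{T:BW} leaves out, including the critical one.

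\begin{thm}\label{T:real}
Every LDS of growth at most $2$ is PI rectifiable.
\end{thm}

Larger targets allow faster growth. Recall that $Y$ \emph{contains the spaces
$\ell_q^N$ uniformly} if for some $\lambda$ and every $N$ there is a linear
$T:\ell_q^N\to Y$ with $\|v\|\le\|Tv\|\le\lambda\|v\|$.

\begin{thm}\label{T:vector}
A $Y$-LDS $X$ is PI rectifiable in each of the following cases.
\begin{enumerate}
\item\label{V.q} For some $1<q<\infty$, $X$ has growth at most $q$ and $Y$
contains the spaces $\ell_q^N$ uniformly.
\item\label{V.1} $X$ has growth at most $3$ and $Y$ contains the spaces
$\ell_1^N$ uniformly.
\item\label{V.J} $X$ has analytic dimension at most one and $Y$ is not
superreflexive.
\item\label{V.inf} $Y$ contains the spaces $\ell_\infty^N$ uniformly.
\end{enumerate}
\end{thm}

The closest earlier statements concern the particular spaces of \cite{BW},
which are Laakso spaces with shortcuts. For these, \cite{BW} contains
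counterparts of Theorem~\ref{T:real} and of \ref{V.q} below the critical
dimension, and of \ref{V.J}. Statement \ref{V.inf} is a mild extension of
Theorem~\ref{T:EB}, for which the $\ell_1$-sum of the spaces $\ell_\infty^N$ is
known to suffice as a target (see \cite{Sc}).

In view of \ref{V.J} one might expect that differentiability of
$\ell_1$-valued maps always implies PI rectifiability. This is false, and the
number $3$ in \ref{V.1} and the restriction on the charts in \ref{V.J} are both
optimal. Recall that a Banach lattice is \emph{$q$-concave} if
$(\sum\|y_i\|^q)^{1/q}\le C\|(\sum|y_i|^q)^{1/q}\|$ for some $C$ and all finite
sequences $(y_i)$.

\begin{thm}\label{T:example}
For every $Q>3$ there is a compact, Ahlfors $Q$-regular, purely PI
unrectifiable $\ell_1$-LDS of analytic dimension two. It is a $Y$-LDS whenever
$Y$ has the RNP and is isomorphic to a subspace of a $q$-concave Banach lattice
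with $q\ge1$ and $2q+1<Q$.
\end{thm}

Together these theorems give three complete classifications. In the first of
them, notice the jump of the critical dimension at $p=1$.

\begin{cor}\label{C:dim}
A purely PI unrectifiable, Ahlfors $Q$-regular $Y$-LDS exists if and only if
\[Q>\begin{cases}
2&\text{for $Y=\R$,}\\
\max(2,p)&\text{for $Y=\ell_p$, $1<p<\infty$,}\\
3&\text{for $Y=\ell_1$.}
\end{cases}\]
For the remaining $Q$, every Ahlfors $Q$-regular $Y$-LDS is PI rectifiable.
\end{cor}

\begin{cor}\label{C:super}
A purely PI unrectifiable $Y$-LDS of analytic dimension one exists if and only
if $Y$ is superreflexive.
\end{cor}

\begin{cor}\label{C:lattice}
Let $Y$ be a Banach lattice with the RNP. A purely PI unrectifiable $Y$-LDS
exists if and only if $Y$ has finite cotype.
\end{cor}

Nothing is lost by assuming the RNP, since without it almost every point of a
$Y$-LDS is isolated \cite[Section~2.2]{BW}. We do not know whether
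Corollary~\ref{C:lattice} holds without the lattice assumption.

The proofs of Theorems~\ref{T:real} and~\ref{T:vector} use a recursion at separated scales, as in the construction
by which Maleva and Preiss~\cite{MP} obtain Lipschitz functions that are
non-differentiable on given null sets in $\R^n$. They perturb a function
repeatedly, each time at a scale on which it is nearly affine. Each
perturbation is localised by averaging over nested sets, which keeps its
derivative close to a prescribed segment \cite[Lemma~2.6]{MP}. When this
segment is chosen parallel to the derivative of the function already built,
convexity prevents the Lipschitz constant from growing \cite[Lemma~2.9]{MP}.
For $\ell_1$-valued maps we use a similar convexity argument in each coordinate. Since our sets have
positive measure, the derivative can stay close to the segment only in the
mean. The perturbation lives in a thin slab, which has growth $Q-1$, and the
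price of leaving the segment is quadratic. So the perturbation can be cut off
cheaply when $Q-1\le2$.

Sums of functions living at separated scales were used in metric spaces in
\cite{Ba,BL}. The use of orthogonality to control such sums on Laakso spaces
appears in \cite{BW}, where it is credited to Eriksson-Bique. The sources of
the ideas behind Theorem~\ref{T:example} are given in Section~\ref{examples}.

\section{Technical lemmas}\label{lemmas}

The Euclidean norm is denoted by $|\cdot|$, and derivatives of real functions
are regarded as vectors in $\R^n$. We first collect the known facts that we use.

\begin{lem}\label{L:known}
Let $X$ be a $Y$-LDS.
\begin{enumerate}
\item\label{K.por} {\rm(\cite[Section 2]{BS})} For almost every $x$,
$\limsup_{r\searrow0}\mu(B(x,2r))/\mu(B(x,r))<\infty$, and the Vitali covering
theorem and the Lebesgue differentiation theorem hold. If $F$ is measurable,
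then for almost every $x\in F$ we have $\dist(y,F)=o(d(x,y))$ as $y\to x$.
\item\label{K.sub} {\rm(\cite[Lemma 2.10]{BL}, \cite[Section 2.2]{BW})} $X$ is
an LDS, and each of its compact subsets of positive measure is a $Y$-LDS.
\item\label{K.lsc} {\rm(\cite[Lemma 7.3]{BES}, \cite[Section 2.2]{BW})} If
uniformly Lipschitz maps $f_j:X\to Y$ converge pointwise to $f$ and
$\mu(E)<\infty$, then
$\int_E\Lip_x(f)\,d\mu\le\liminf_j\int_E\Lip_x(f_j)\,d\mu$.
\item\label{K.zero} {\rm(\cite[Remark 4.10]{Ba})} Almost every point of a chart
of dimension zero is isolated.
\end{enumerate}
\end{lem}

By \ref{K.por}, two Lipschitz functions have the same derivative almost
everywhere on the set where they agree. Hence maxima, minima and absolute
values are differentiated by the usual rules. We also note that a finite sum of
$C$-Lipschitz maps that are non-zero on disjoint sets is $2C$-Lipschitz, since
at most two of the summands matter for a given pair of points.

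We call a compact subset $K$ of an LDS \emph{regular of order $Q$} if
$\mu(K)>0$, $K$ lies in a chart $(U,\phi)$ with $n\ge1$ and $\Lip(\phi)\le1$,
and there is $L\ge1$ such that
\begin{equation}\label{E:reg}
|e|\le L\Lip_x(\spr e\phi)\quad\text{and}\quad
\limsup_{r\searrow0}\frac{\mu(B(x,\lambda r))}{\mu(B(x,r))}<L\lambda^Q
\end{equation}
for all $x\in K$, $e\in\R^n$ and $\lambda\ge1$. Uniqueness of derivatives says
that $e\mapsto\Lip_x(\spr e\phi)$ is a norm. So by Lemma~\ref{L:known}, after
rescaling the charts, countably many regular sets cover almost all
non-isolated points. If $X$ has growth at most $Q$, they may all be taken of
order $Q$. A real Lipschitz function $g$ satisfies
$\Lip_x(g)\le|Dg(x)|\le L\Lip_x(g)$ almost everywhere in $K$.

\begin{lem}\label{L:weak}
If $K$ is regular and uniformly Lipschitz functions $g_j:X\to\R$ converge
pointwise to zero, then $Dg_j\to0$ weakly$^*$ in $L^\infty(K,\R^n)$.
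\end{lem}

\begin{proof}
Let $v$ be the weak$^*$ limit of a subsequence. By Mazur's lemma there are
convex combinations $\tilde g_j$ of its tails with $D\tilde g_j\to v$ in
$L^1(K,\R^n)$. Lemma~\ref{L:known}\ref{K.lsc}, applied to
$\tilde g_i-\tilde g_j$ as $j\to\infty$, gives
$\int_K|D\tilde g_i|\,d\mu\le L\int_K|D\tilde g_i-v|\,d\mu$. Letting
$i\to\infty$, we get $v=0$.
\end{proof}

Failure of PI rectifiability enters only through the next lemma. It provides
functions that separate nearby points while having almost no derivative.
Similar functions are obtained from curves in \cite{BL}.

\begin{lem}\label{L:gap}
Suppose an LDS $X$ is not PI rectifiable. Then there are $c\in(0,\frac12]$ and
a regular set $K$, of order $Q$ if $X$ has growth at most $Q$, with the
following property. For every $x\in K$ there are positive numbers $r_j\to0$ and
functions $u_j:X\to[0,1]$ such that
\begin{enumerate}
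\item\label{G.1} $\Lip(u_j)\le1/(cr_j)$, $u_j=1$ on $B(x,cr_j)$, and $u_j$
vanishes at some point of $B(x,r_j)$;
\item\label{G.2} $r_j\|Du_j\|_{L^\infty(K\cap B(x,Ar_j))}\to0$ for every
$A\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Theorem~\ref{T:EB} gives a space $Z$ with the RNP, a Lipschitz map $F:X\to Z$
and a regular set $K$ of the required order such that $F$ fails to be
differentiable almost everywhere in $K$. We may assume that $Z$ is separable.

For $\xi\in L^1(K)$ and $i\le n$, the functional
$z^*\mapsto\int_K\xi\,D_i(z^*\circ F)\,d\mu$ on $Z^*$ is weak$^*$ sequentially
continuous by Lemma~\ref{L:weak}, and so it belongs to $Z$. This defines $n$
bounded operators $L^1(K)\to Z$. Representing them with the help of the RNP, we
obtain a bounded measurable map $T$ of $K$ to the space of linear maps
$\R^n\to Z$ such that, for each $z^*$, $D(z^*\circ F)=z^*\circ T$ almost
everywhere in $K$.

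Put $F_x:=F-T(x)\circ\phi$. If $\Lip_x(F_x)=0$, then $F$ is differentiable at
$x$, the derivative being unique by \eqref{E:reg}. So the measurable function
$x\mapsto\Lip_x(F_x)$ is positive on a set of positive measure. Using Lusin's
theorem, we shrink $K$ so that $T$ is continuous on $K$ and, for some $a,b>0$,
$2a<\Lip_x(F_x)\le\Lip(F_x)\le b$ for every $x\in K$.

Given $x\in K$, choose $y_j\to x$ with $r_j:=d(x,y_j)>0$, and functionals
$z_j^*$ of norm one, such that $g_j:=z_j^*\circ(F_x-F_x(y_j))$ satisfies
$g_j(x)>2ar_j$. Then $u_j:=\min(1,g_j^+/(ar_j))$ satisfies \ref{G.1} with
$c:=a/b$. Since $r_j|Du_j|\le\|T-T(x)\|/a$ almost everywhere in $K$,
continuity of $T$ gives \ref{G.2}.
\end{proof}

The following estimate of the measure of thin slabs is responsible for the
additional dimension in the case of $\ell_1$.

\begin{lem}\label{L:slab}
Let $K$ be regular. For almost every $x\in K$, every unit vector $e$, every
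$\kappa\in(0,1)$ and all sufficiently small $R>0$,
\[\mu\{y\in K\cap B(x,R):|\spr e{\phi(y)-\phi(x)}|<\kappa R\}
\le2L\kappa\,\mu(B(x,2R)).\]
\end{lem}

\begin{proof}
Let $\omega(x,R)$ be the supremum of $|\int_KDg\,d\mu|/\mu(B(x,R))$ over the
$2$-Lipschitz functions $g$ that vanish outside $B(x,R)$ and satisfy $|g|\le R$.
We claim that $\omega(x,R)\to0$ as $R\to0$ for almost every $x\in K$.
Otherwise there are $i\le n$, $\eps>0$ and a set $S\subset K$ with
$\mu^*(S)>0$, each point of which is the centre of arbitrarily small balls $B$
carrying such a function with $\int_KD_ig\,d\mu>\eps\mu(B)$. By Vitali's theorem
we can select finitely many disjoint such balls with radii below $1/j$ and total
measure at least $\mu^*(S)/2$. The sums $g_j$ of the corresponding functions
are $4$-Lipschitz, tend to zero uniformly, and satisfy
$\int_KD_ig_j\,d\mu\ge\eps\mu^*(S)/2$. This contradicts Lemma~\ref{L:weak}.

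Let $w$ be the truncation of $\spr e{\phi-\phi(x)}$ to $[-\kappa R,\kappa R]$,
let $\chi:=\min(1,(2-d(\cdot,x)/R)^+)$ and $g:=\chi w$. If $S$ denotes the set
in the statement, then almost everywhere in $K$,
\[\spr e{Dg}=\chi\spr e{Dw}+w\spr e{D\chi}\ge\1_S-L\kappa\1_{B(x,2R)}.\]
Hence $\mu(S)\le(L\kappa+\omega(x,2R))\mu(B(x,2R))$.
\end{proof}

For the rest of this section we fix $K$ and $c$ from Lemma~\ref{L:gap},
together with the corresponding $\phi$, $n$, $L$ and $Q$. We construct maps into
finite-dimensional spaces $V$, treating four cases at once:
\begin{enumerate}[label=(\Alph*)]
\item\label{A} $Q\le2$, $q=2$ and $V=\R$;
\item\label{B} $Q\le q$, $1<q<\infty$ and $V=\ell_q^N$;
\item\label{C} $Q\le3$, $q=1$ and $V=\ell_1^N$;
\item\label{D} $n=1$, $q=1$ and $V=\ell_1^N$.
\end{enumerate}
We let $\|v\|_*:=\|v\|$ in the first three cases and
$\|v\|_*:=\max_k|v^1+\dots+v^k|$ in case \ref{D}. A map $h:X\to V$ is called
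\emph{steep} at $x$ if $\|h(y)-h(x)\|_*>d(x,y)$ for some $y\in X$. For a
Lipschitz $f:X\to V$ with coordinates $f^l$ we put
\[\Psi_f:=\sum_l|Df^l|^q,\]
and notice that $\Lip_x(f)\le\Psi_f(x)^{1/q}$ almost everywhere in $K$.

Each step of the construction replaces $V$ by a space $V'\supset V$. In case
\ref{A}, $V'=V$. In case \ref{B}, $V'=\ell_q^{N+1}$ and $v$ is identified with
$(v,0)$. In cases \ref{C} and \ref{D}, $V'=\ell_1^{2N}$ and $v$ is identified
with $\frac12(v^1,v^1,v^2,v^2,\dots,v^N,v^N)$. These identifications preserve
both norms, the sum of the coordinates, and $\Psi_f$.

The main point is the construction of a single perturbation. Let $C_0:=33/c$.

\begin{lem}\label{L:bump}
For every $\alpha\in(0,1)$ there is $A\ge1$ with the following property. Let
$f:X\to V$ be Lipschitz. For almost every $x\in K$, subject to
$\alpha\le\Psi_f(x)\le1$ if $q=1$, there are arbitrarily small $r>0$ and maps
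$\psi:X\to V'$ such that
\begin{enumerate}
\item\label{P.1} $\Lip(\psi)\le C_0$, $\|\psi\|\le C_0r$, $\psi=0$ outside
$B(x,Ar)$ and, if $q=1$, the coordinates of $\psi$ add up to zero;
\item\label{P.2} $\|\psi\|_*\ge3r$ on $B(x,cr)$, and $\psi$ vanishes at some
point of $B(x,r)$;
\item\label{P.3}
$\int_K\bigl(\frac12\Psi_{f+\psi}+\frac12\Psi_{f-\psi}-\Psi_f\bigr)\,d\mu
\le\frac12\alpha\,\mu(B(x,cr))$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $m\ge L$ be an integer, to be chosen depending on $\alpha,c,L,Q,q$ only, and
put $A:=2^{m+7}/\alpha$. We may assume that $f$ is differentiable at $x$, that
$x$ is a Lebesgue point of $\1_KDf$, and that Lemma~\ref{L:slab} holds at $x$.
We let $r,u$ run through the sequences from Lemma~\ref{L:gap}, and $o(1)$ refers
to this limit. Constants $C$ depend only on $c,L,Q,q$.

Put $s:=r$ if $q>1$ and $s:=64r/\Psi_f(x)$ if $q=1$, so that $2^{m+1}s\le Ar$.
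We use the logarithmic cut-off
\[\chi:=\frac1m\sum_{i=1}^m\min\bigl(1,(2-d(\cdot,x)/(2^is))^+\bigr).\]
It is $1/s$-Lipschitz, equals one on $B(x,2s)$ and vanishes outside
$B(x,Ar)$. Almost everywhere in $K$ we have
\begin{equation}\label{E:chi}
s|D\chi|\le L2^{-i}/m\quad\text{on }B(x,2^{i+1}s)\setminus B(x,2^is),\quad
1\le i\le m,
\end{equation}
and $D\chi=0$ off these annuli.

In cases \ref{A} and \ref{B} let $\psi$ be $3ru\chi$ times the last basis vector
of $V'$. Then \ref{P.1} and \ref{P.2} are clear. The integrand in \ref{P.3} is
$|D(3ru\chi)|^q$. By \eqref{E:chi}, \eqref{E:reg} and
Lemma~\ref{L:gap}\ref{G.2}, its integral is at most
\[\Bigl(C\sum_{i=1}^m(m2^i)^{-q}2^{iQ}+o(1)\Bigr)\mu(B(x,cr))
\le(Cm^{1-q}+o(1))\mu(B(x,cr)).\]
This gives \ref{P.3} when $m$ is large and $r$ is small.

Now let $q=1$. Write $f^l$ for the coordinates of $f$ in $V'$, and put
$v_l:=Df^l(x)$ and $\Lambda:=\sum_l|v_l|=\Psi_f(x)$. Define
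\[w_l:=\bigl(s|v_l|-|\spr{v_l}{\phi-\phi(x)}|\bigr)^+\quad\text{and}\quad
\psi^l:=\tfrac12\eps_l\,u\chi w_l,\]
with $\eps_l\in[-1,1]$ chosen as follows. In case \ref{C}, $\eps_l:=(-1)^l$. In
case \ref{D} we use that $|v_l|\le\Lambda/2$ for every $l$ to find $k$ with
$a:=\Lambda^{-1}\sum_{l\le k}|v_l|\in[\frac14,\frac34]$. We then let
$\eps_l:=1-a$ for $l\le k$ and $\eps_l:=-a$ for $l>k$.

The coordinates of $\psi$ add up to zero: in case \ref{C} because
$w_{2l-1}=w_{2l}$, and in case \ref{D} because
$w_l=|v_l|(s-|\phi-\phi(x)|)^+$ and $\sum_l\eps_l|v_l|=0$. Since
$w_l\le s|v_l|$ and $\Lip(w_l)\le|v_l|$, we have $\|\psi\|\le32r$ and
$\Lip(\psi)\le\Lambda+32/c$. On $B(x,cr)$ we have $u=\chi=1$ and
$w_l\ge s|v_l|/2$, so in both cases
$\|\psi\|_*\ge\frac3{16}\cdot\frac14\Lambda s=3r$ there. This proves \ref{P.1}
and \ref{P.2}.

The integrand in \ref{P.3} vanishes outside $B(x,Ar)$, and coordinates with
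$v_l=0$ contribute nothing to it. For the other coordinates, almost everywhere
in $K\cap B(x,Ar)$,
\begin{equation}\label{E:segment}
D\psi^l=\theta_lv_l+z_l,\quad\text{where }|\theta_l|\le\tfrac12\text{ and }
|z_l|\le\tfrac12s|v_l|(|D\chi|+|Du|)\1_{\{w_l>0\}}.
\end{equation}
The contribution of the $l$-th coordinate is at most $2|Df^l-v_l|+b_l$, where
\[b_l:=\tfrac12|(1+\theta_l)v_l+z_l|+\tfrac12|(1-\theta_l)v_l-z_l|-|v_l|.\]
The integral of $|Df^l-v_l|$ over $K\cap B(x,Ar)$ is $o(1)\mu(B(x,cr))$, so it
remains to estimate $b_l$.

In case \ref{D}, \eqref{E:chi} and \eqref{E:segment} give $|z_l|\le|v_l|/2$ for
small $r$. As $v_l$ and $z_l$ are real numbers, $b_l=0$.

In case \ref{C} we apply the inequality
$|v+z|\le|v|+\spr vz/|v|+|z|^2/(2|v|)$ to both terms of $b_l$. The linear terms
cancel, and we get $b_l\le|z_l|^2/|v_l|$. For small $r$, Lemma~\ref{L:slab} with
$\kappa=2^{-i-1}$, \eqref{E:reg} and $Q\le3$ give
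\[\mu\bigl(K\cap\{w_l>0\}\cap B(x,2^{i+1}s)\bigr)\le L2^{-i}\mu(B(x,2^{i+2}s))
\le C\alpha^{-3}4^i\mu(B(x,cr))\]
for $1\le i\le m$. Combining this with \eqref{E:chi}, \eqref{E:segment},
Lemma~\ref{L:gap}\ref{G.2} and $\Lambda\le1$, we obtain
\[\sum_l\int_{K\cap B(x,Ar)}b_l\,d\mu\le(C\alpha^{-3}/m+o(1))\mu(B(x,cr)).\]
So \ref{P.3} again holds when $m$ is large and $r$ is small.
\end{proof}

We next spread these perturbations over a given set.

\begin{lem}\label{L:layer}
For every $\alpha\in(0,1)$ there is $t\in(0,1)$ with the following property.
Suppose $E\subset K$ is compact, $\rho>0$, $f:X\to V$ is Lipschitz and, if $q=1$,
$\alpha\le\Psi_f\le1$ almost everywhere in $E$. Then there is a
$2C_0$-Lipschitz map $h:X\to V'$ such that
\begin{enumerate}
\item\label{Y.1} $\|h\|\le\rho$, $h(y)=0$ when $\dist(y,E)>\rho$ and, if $q=1$,
the coordinates of $h$ add up to zero;
\item\label{Y.2} the set $W$ of points of $E$ at which $h$ is steep has
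$\mu(W)\ge t\mu(E)$;
\item\label{Y.3} $\int_E\Psi_{f+h}\,d\mu\le\int_E\Psi_f\,d\mu+\alpha\mu(W)$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the balls $B(x,Ar)$ from Lemma~\ref{L:bump} for which $x\in E$,
$\max(A,C_0)r\le\rho$ and
\[\mu(E\cap B(x,cr))\ge\tfrac12\mu(B(x,cr))
\ge\tfrac12L^{-1}(c/A)^Q\mu(B(x,Ar)).\]
They form a fine cover of almost all of $E$. So finitely many disjoint ones,
$B(x_j,Ar_j)$, have total measure at least $\mu(E)/2$. Let $\psi$ be the sum of
the corresponding maps. Both $\psi$ and $-\psi$ are $2C_0$-Lipschitz, satisfy
\ref{Y.1}, and are steep at every point of every $B(x_j,cr_j)$. Hence
$\mu(W)\ge\frac12\sum_j\mu(B(x_j,cr_j))$, which gives \ref{Y.2} with
$t:=\frac14L^{-1}(c/A)^Q$. Adding the estimates of Lemma~\ref{L:bump}\ref{P.3},
whose integrands are non-negative by convexity, we get
\[\tfrac12\int_E\Psi_{f+\psi}\,d\mu+\tfrac12\int_E\Psi_{f-\psi}\,d\mu
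\le\int_E\Psi_f\,d\mu+\alpha\mu(W).\]
So \ref{Y.3} holds for $h=\psi$ or for $h=-\psi$.
\end{proof}

The proportion $t$ may be very small, so Lemma~\ref{L:layer} has to be used many
times. This does no harm, because the cost of each step is proportional to the
measure that the step takes care of.

\begin{lem}\label{L:rec}
For every $\eta\in(0,1)$ and $\rho_0>0$ there are a space $V$ of the kind
considered, $2C_0$-Lipschitz maps $h_1,\dots,h_m:X\to V$, positive numbers
$\rho_1,\dots,\rho_m$ and a compact set $F\subset K$ with
$\mu(K\setminus F)<\eta$ such that, with $f_k:=h_1+\dots+h_k$,
\begin{enumerate}
\item\label{R.1} $\rho_k\le\rho_{k-1}/2$ and $\|h_k\|\le\eta\rho_{k-1}$;
\item\label{R.2} $\|f_k(y)-f_k(x)\|\le\eta\,d(x,y)$ whenever $x\in F$ and
$y\in B(x,\rho_k)$;
\item\label{R.3} at every point of $F$ one of the maps $h_k$ is steep.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\tau:=(\eta/2)^q$, choose $\alpha\in(0,\tau)$ with
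$2\alpha\mu(K)<\tau\eta/3$, and take $t$ from Lemma~\ref{L:layer}. Let $E_0:=K$.
We start with the real function $h_1:=0$ if $q>1$, and
$h_1:=\alpha\dist(\phi^1,\eta\rho_0\Z)$ if $q=1$. In the latter case
$|Dh_1|=\alpha$ almost everywhere in $K$, because $|D\phi^1|=1$ and so the level
sets of $\phi^1$ meet $K$ in null sets.

Suppose that $h_1,\dots,h_k$, $\rho_{k-1}$ and a compact set $E_{k-1}$ have been
defined. Let $W_k$ be the set of points of $E_{k-1}$ at which $h_k$ is steep, and
let $B_k:=E_{k-1}\cap\{\Psi_{f_k}>\tau\}$. Almost everywhere in
$E_{k-1}\setminus B_k$ we have $\Lip_x(f_k)\le\eta/2$. So we can find
$\rho_k\le\rho_{k-1}/2$ and compact sets
\[F_k\subset W_k\setminus B_k,\qquad E_k\subset E_{k-1}\setminus(W_k\cup B_k)\]
that cover $E_{k-1}\setminus B_k$ up to measure $2^{-k}\eta/3$, such that the
inequality in \ref{R.2} holds for this $k$ and all $x\in F_k\cup E_k$.
Decreasing $\rho_k$, we also arrange that $\dist(F_k,E_k)>2\rho_k$. Now let
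$h_{k+1}$ be given by Lemma~\ref{L:layer} for $E_k$, $\eta\rho_k$ and $f_k$, and
replace $V$ by $V'$. When $q=1$ the lemma applies, since $\Psi_{f_k}\le\tau$ on
$E_k$, and $\Psi_{f_k}\ge|Dh_1|=\alpha$ because the coordinates of $f_k$ add up
to $h_1$.

Since $\mu(E_{k+1})\le(1-t)\mu(E_k)$, we may stop at an $m$ for which
$\mu(E_m)<\eta/3$. Put $F:=F_1\cup\dots\cup F_m$. Then \ref{R.1} and \ref{R.3}
hold. To see \ref{R.2}, let $x\in F_j$. For $k\le j$ we have
$x\in F_k\cup E_k$, and for $k>j$ we have $f_k=f_j$ on $B(x,\rho_j)$.

Finally, for $k\ge2$,
\[\int_{E_k}\Psi_{f_k}\,d\mu+\tau\mu(B_k)\le\int_{E_{k-1}}\Psi_{f_k}\,d\mu
\le\int_{E_{k-1}}\Psi_{f_{k-1}}\,d\mu+\alpha\mu(W_k),\]
while for $k=1$ the left side is at most $\alpha\mu(K)$. The sets $W_k$ are
disjoint, so summation gives $\tau\sum_k\mu(B_k)\le2\alpha\mu(K)$. Hence
\[\mu(K\setminus F)\le\mu(E_m)+\sum_k\mu(B_k)+\eta/3<\eta.\qedhere\]
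\end{proof}

\section{Proofs of main results}\label{proofs}

\begin{proof}[Proof of Theorems \ref{T:real} and \ref{T:vector}]
Let $X$ be the given $Y$-LDS, where $Y=\R$ in Theorem~\ref{T:real}. Suppose that
it is not PI rectifiable, and take $K$ from Lemma~\ref{L:gap}. We first observe
that one of the cases \ref{A}--\ref{D} occurs, in such a way that for some
$\lambda\ge1$ each of its spaces $V$ admits a linear map $T:V\to Y$ with
\begin{equation}\label{E:T}
\|v\|_*\le\|Tv\|\le\lambda\|v\|.
\end{equation}
For Theorem~\ref{T:real} this is case \ref{A}, and for parts \ref{V.q} and
\ref{V.1} of Theorem~\ref{T:vector} it is \ref{B} and \ref{C}, respectively. For
\ref{V.inf} we use \ref{B} with any $q>\max(1,Q)$, where $Q$ is the order of
$K$, since every finite-dimensional space is $2$-isomorphic to a subspace of
some $\ell_\infty^N$. For \ref{V.J} we use \ref{D} and the following theorem of
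James (see \cite[Chapter~11]{Pi}). If $Y$ is not superreflexive, then for every
$N$ there are vectors $y_1,\dots,y_N$ and functionals $y_1^*,\dots,y_N^*$, all of
norm at most one, with $y_k^*(y_l)=\frac12$ for $l\le k$ and $y_k^*(y_l)=0$ for
$l>k$. Thus $Tv:=2\sum_lv^ly_l$ satisfies \eqref{E:T} with $\lambda=2$.

Choose $\eta_i>0$ with $\sum_i\eta_i<\min(\mu(K),1/(16\lambda))$. Apply
Lemma~\ref{L:rec} successively with $\eta_1,\eta_2,\dots$. The first application
starts from some $\rho_0>\operatorname{diam}K$, and each later one starts from
the last radius of its predecessor. Compose the maps obtained with the operators
from \eqref{E:T}, and list all maps and radii in their order of appearance. Let
$F$ be the intersection of the compact sets obtained, so that $\mu(F)>0$. We get
$2\lambda C_0$-Lipschitz maps $h_k:X\to Y$ and numbers $\rho_k$ such that, with
$f_0:=0$ and $f_k:=h_1+\dots+h_k$,
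\begin{enumerate}[label=(\alph*)]
\item\label{S.a} $\rho_k\le\rho_{k-1}/2$ and $\|h_k\|\le\rho_{k-1}/16$;
\item\label{S.b} $\|f_k(y)-f_k(x)\|\le d(x,y)/16$ whenever $x\in F$ and
$y\in B(x,\rho_k)$;
\item\label{S.c} for every $x\in F$ there are infinitely many $k$ for which some
$y_k\in X$ satisfies $\|h_k(y_k)-h_k(x)\|>d(x,y_k)$.
\end{enumerate}

By \ref{S.a}, the maps $f_k$ converge uniformly to a map $f_\infty$, and
$\|f_j-f_k\|\le\rho_k/8$ for $k\le j\le\infty$. So for such $j$, for $x\in F$ and
for $y\in B(x,\rho_{k-1})$,
\begin{equation}\label{E:one}
\|f_j(y)-f_j(x)-(h_k(y)-h_k(x))\|\le d(x,y)/16+\rho_k/4.
\end{equation}
Given distinct $x,y\in F$, choose $k$ with $\rho_k<d(x,y)\le\rho_{k-1}$. Using
\eqref{E:one} for $j\ge k$ and \ref{S.b} for $j<k$, we see that all the maps
$f_j|_F$ are $(2\lambda C_0+1)$-Lipschitz. As $F$ is a $Y$-LDS,
Lemma~\ref{L:known}\ref{K.lsc} and \ref{S.b} give
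\begin{equation}\label{E:small}
\int_F\Lip_x(f_\infty|_F)\,d\mu\le\mu(F)/16.
\end{equation}

On the other hand, let $x\in F$ satisfy $\dist(y,F)=o(d(x,y))$, let $k$ and $y_k$
be as in \ref{S.c}, and put $d_k:=d(x,y_k)$. Then $d_k<\rho_{k-1}/8$ by
\ref{S.a}, and $d_k>\rho_k$ by \ref{S.b} used for $f_{k-1}$ and $f_k$. Choose
$y_k'\in F$ with $d(y_k,y_k')=o(d_k)$. For large $k$, \eqref{E:one} gives
\[\|f_\infty(y_k')-f_\infty(x)\|\ge\bigl(1-\tfrac1{16}-\tfrac14-o(1)\bigr)d_k.\]
Thus $\Lip_x(f_\infty|_F)\ge\frac12$ almost everywhere in $F$, which contradicts
\eqref{E:small}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:dim}]
Since a $Y$-LDS is an LDS, the last statement follows from Theorem~\ref{T:real}
and Theorem~\ref{T:vector}\ref{V.q},\ref{V.1}. The examples for $\ell_1$ come
from Theorem~\ref{T:example}. The others come from Theorem~\ref{T:BW}, because
$\R$ is $2$-uniformly convex and $\ell_p$ is $\max(2,p)$-uniformly convex for
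$1<p<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:super}]
A superreflexive space has an equivalent $q$-uniformly convex norm for some
$q<\infty$ \cite[Chapters 10 and 11]{Pi}, so Theorem~\ref{T:BW} applies with
$Q>q$. The converse is Theorem~\ref{T:vector}\ref{V.J}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:lattice}]
By \cite[Section 1.f]{LT}, a Banach lattice of finite cotype is $q$-concave for
some $q<\infty$, and every other Banach lattice contains the spaces
$\ell_\infty^N$ uniformly. In the first case we use Theorem~\ref{T:example} with
$Q>2q+1$, and in the second Theorem~\ref{T:vector}\ref{V.inf}.
\end{proof}

\section{Examples}\label{examples}

Here we prove Theorem~\ref{T:example}. The spaces are obtained by gluing copies
of a square in the manner of Laakso~\cite{La} and adding shortcuts, as in
\cite{LLR,Sc,BW}. We follow \cite{Sc,BW} in deducing differentiability from the
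fact that a Lipschitz map nearly collapses most shortcuts. Their proofs of this
fact rest on uniform convexity, which is not available to us. We use instead
monotonicity along lines, which was developed for $L^1$-valued maps in
\cite{CK2,CKN} and applied to a two-dimensional version of Laakso's construction
by Lee and Sidiropoulos~\cite{LS}. The sharp exponent comes from testing
monotonicity on odd cycles of nearly antipodal points, familiar from Borsuk
graphs.

\begin{exm}\label{X}
Fix $Q>3$ and put $\delta_j:=3^{-j}$. Choose integers
$2\le M_j\le M:=\lceil3^{Q-2}\rceil$ such that $M_1\cdots M_j$ is comparable to
$\delta_j^{2-Q}$, uniformly in $j$. Let $\Sigma:=\prod_{j\ge1}\{1,\dots,M_j\}$
carry the uniform product measure $\nu$. The sequences that agree with $\sigma$
in the first $j$ digits form the \emph{cylinder} $[\sigma]_j$ of level $j$.

A \emph{square of level $j$} is a closed triadic subsquare of $[0,1]^2$ of side
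$\delta_j$. For $j\ge1$ it is \emph{central} if it is the middle one of the nine
children of its parent. Let $\Gamma_j$ be the union of the boundaries of the
central squares of level $j$.

For $l\ge1$ let $m_l$ be the least integer with $3^{m_lQ}\ge l$, and put
\[k_1:=2,\qquad k_{l+1}:=k_l+m_l+2,\qquad r_l:=\delta_{k_l+m_l}.\]
Let $P_l$ be the set of centres of the non-central squares of level $k_l-1$. A
point of $P_l$ is the centre of a central square of each level $j\ge k_l$. In
particular, the sets $P_l$ are disjoint.

In $\Omega:=[0,1]^2\times\Sigma$ we allow the following moves from $(x,\sigma)$:
\begin{enumerate}[label=(\alph*)]
\item\label{M.a} to $(x',\sigma)$, at cost $|x-x'|$;
\item\label{M.b} to $(x,\sigma')$, at cost $\delta_j$, where $j$ is the first
digit in which $\sigma$ and $\sigma'$ differ;
\item\label{M.c} if $x\in\Gamma_j$, a change of the $j$-th digit alone, at no
cost;
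\item\label{M.d} if $x\in P_l$ and $\sigma_j=1$ for all $j>k_l$, a change of the
$k_l$-th digit alone, at cost $r_l$.
\end{enumerate}
A move of the last kind is a \emph{shortcut} of length $r_l$. Let $d$ be the
infimum of the total costs of finite chains of moves, $X$ the metric space
obtained by identifying points at distance zero, and $\mu$ the image of
$\mathcal L^2\times\nu$.
\end{exm}

The space $X$ is compact, being a continuous image of $\Omega$. The map
$\pi(x,\sigma):=x$ is $1$-Lipschitz on $X$ and isometric on each sheet
$[0,1]^2\times\{\sigma\}$, so derivatives with respect to $\pi$ are unique. If
$x$ lies in none of the closed null sets $\Gamma_j$, then the cost of the chains
from $(x,\sigma)$ that change a given digit is bounded away from zero. Hence the
quotient map is one-to-one on a Borel set of full measure, and we may identify
measurable functions on $\Omega$ with those on $X$. Unless indicated otherwise,
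constants $C$ now depend only on $Q$ and $q$.

For $x\in[0,1]^2$ let $D_i(x)$ be the set of points of $[0,1]^2$ whose
coordinates differ from those of $x$ by at most $\delta_i$. A \emph{box of level
$i$} over $x$ is a set $D_i(x)\times S$, where $S$ is a cylinder of level $i$.
Its diameter is at most $4\delta_i$ and its measure is comparable to
$\delta_i^Q$.

\begin{lem}\label{L:boxes}
There are at most $M^2$ boxes of level $i$ over $x$ which together contain all
chains of cost less than $\delta_i/2$ starting at $(x,\sigma)$. Such a chain
passes from one of these boxes to another only by moves \ref{M.c} and \ref{M.d}.
Consequently, $X$ is Ahlfors $Q$-regular.
\end{lem}

\begin{proof}
The chains stay over the open disc with centre $x$ and radius $\delta_i/2$, and
their moves \ref{M.a} and \ref{M.b} do not change the first $i$ digits. Since
$\dist(\Gamma_j,\Gamma_{j'})\ge\delta_{j'}$ for $j<j'$, the disc meets at most one
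$\Gamma_j$ with $j\le i$. It also meets at most one $P_l$ with $k_l\le i$, as
these sets are disjoint and consist of centres of squares of level $i$. So at
most two of the first $i$ digits can change. This gives the upper estimate for
the measure of balls. The lower one holds because the ball of radius $4\delta_i$
about any point contains a box of level $i$.
\end{proof}

For elements of a Banach lattice we write
\[[a,s,b]:=|a-s|+|s-b|-|a-b|\ge0.\]
For real numbers this is twice the distance of $s$ from the interval with end
points $a$ and $b$.

\begin{lem}\label{L:odd}
If $N$ is odd and $s,s'$ and $a_i,s_i,s_i'$, $i\in\Z/N\Z$, belong to a Banach
lattice, then
\[|s-s'|\le2\bigvee_i|s_i-s|+2\bigvee_i|s_i'-s'|
+\sum_i\bigl([a_i,s_i,a_{i+1}]+[a_i,s_i',a_{i+1}]\bigr).\]
\end{lem}

\begin{proof}
The inequality involves only linear and lattice operations, so it suffices to
prove it in $\R$ \cite[Theorem 1.d.1]{LT}. As $N$ is odd, for some $i$ the numbers
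$a_i$ and $a_{i+1}$ lie in the same closed half-line with end point $(s+s')/2$.
Then one of $s,s'$, say $s$, has distance at least $|s-s'|/2$ from the interval
between them. Hence $|s-s'|\le2|s_i-s|+[a_i,s_i,a_{i+1}]$.
\end{proof}

From now on $Y$ is as in Theorem~\ref{T:example}. By \cite[Proposition 1.d.8]{LT}
we may renorm the lattice containing $Y$ so that its $q$-concavity constant is
one. Since $u+v\ge(u^q+v^q)^{1/q}$, we then have
\begin{equation}\label{E:conc}
\|u+v\|^q\ge\|u\|^q+\|v\|^q\quad\text{for }u,v\ge0.
\end{equation}
Fix a $1$-Lipschitz map $f:X\to Y$. A \emph{node} of level $j\ge1$ is a pair
$(I,S)$, where $I$ is a central square of level $j$ and $S$ is a cylinder of level
$j-1$. If $p$ is the centre of $I$, we put
\[\beta(I,S):=\frac1{\delta_j\nu(S)}\int_S
\max_{\sigma'}\|f(p,\sigma)-f(p,\sigma')\|\,d\nu(\sigma),\]
where $\sigma'$ runs over the sequences that differ from $\sigma$ at most in the
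$j$-th digit. Because of the moves \ref{M.b}, $\beta(I,S)\le1$.

\begin{lem}\label{L:carleson}
For every $t\in(0,1)$,
\[\sum_{j\ge1}\delta_j^Q\,\#\{\text{nodes of level $j$ with $\beta>t$}\}
\le Ct^{-2q-1}\log(2/t).\]
\end{lem}

\begin{proof}
Let $N\ge27$ be a power of $3$, to be chosen later, and let $J:=2\log_3N$. Let
$d\gamma$ be the motion invariant measure on lines in the plane, normalised by
$\int\mathcal H^1(\gamma\cap[0,1]^2)\,d\gamma=1$. We ignore the lines parallel to
the axes. If $\gamma$ meets a square $I$ of level $j$ in a non-degenerate segment
with end points $a,b$, put
\[e(I,\gamma,\sigma):=\|f(a,\sigma)-f(b,\sigma)\|^q/|a-b|^{q-1}\le|a-b|,\]
and otherwise put $e(I,\gamma,\sigma):=0$. Let
\[\Delta(I,\gamma,\sigma):=\sum_{I'}e(I',\gamma,\sigma)-e(I,\gamma,\sigma),\]
where $I'$ runs over the subsquares of $I$ of level $j+J$.

These subsquares divide the segment $\gamma\cap I$ into pieces. Let $z$ be an end
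point of one of the pieces, and suppress $\gamma$ and $\sigma$ in the notation.
By \eqref{E:conc}, the triangle inequality and H\"older's inequality,
\begin{align*}
\|f(a)-f(b)\|^q+\|[f(a),f(z),f(b)]\|^q
&\le\bigl(\|f(a)-f(z)\|+\|f(z)-f(b)\|\bigr)^q\\
&\le|a-b|^{q-1}\sum_{I'}e(I').
\end{align*}
So $\Delta\ge0$. Each point of $\gamma\cap I$ is within
$\delta_{j+J}=\delta_j/N^2$ of such an end point, and therefore
\begin{equation}\label{E:defect}
\|[f(a),f(z),f(b)]\|\le(2\delta_j)^{1-1/q}\Delta(I)^{1/q}+2\delta_j/N^2
\quad\text{for every }z\in\gamma\cap I.
\end{equation}
The numbers $\mathcal E_j:=\sum_I\iint e(I,\gamma,\sigma)\,d\gamma\,d\nu$, with the
sum over all squares of level $j$, lie in $[0,1]$. Hence
\begin{equation}\label{E:tele}
\sum_{j\ge1}\sum_I\iint\Delta(I,\gamma,\sigma)\,d\gamma\,d\nu
=\sum_{j\ge1}(\mathcal E_{j+J}-\mathcal E_j)\le J.
\end{equation}

Now fix a node $(I,S)$ of level $j$ with centre $p$. Take independent random
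variables $\theta$, uniform on $[0,2\pi]$, and $\xi_i$, $i\in\Z/N\Z$, uniform on
$[0,1/N]$. As $N+1$ is even, the angles
\[\theta_i:=\theta+i\pi(N+1)/N+\xi_i\]
are well defined modulo $2\pi$. Let $a_i\in\partial I$ be the point seen from $p$
in the direction $\theta_i$, and let $\gamma_i$ be the line through $a_i$ and
$a_{i+1}$. Since $\theta_{i+1}-\theta_i$ differs from $\pi$ by less than $5/N$, the
chord $\gamma_i\cap I$ meets the circle with centre $p$ and radius
$5\delta_j/N<\delta_j/4$. Let $z_i$ be a common point.

The distribution of $\gamma_i$ is at most $CN\delta_j^{-1}\,d\gamma$. Indeed, the
density of $(\theta_i,\theta_{i+1})$ is at most $N$. In terms of the arc length
parameters $s,s'$ of the end points $a,a'$ of a chord, $d\gamma$ is a constant
multiple of $|a-a'|^{-1}\sin\alpha\sin\alpha'\,ds\,ds'$, where $\alpha,\alpha'$ are
the angles between the chord and $\partial I$. For chords passing within
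$\delta_j/4$ of $p$ these sines are bounded below, and arc length on $\partial I$
is comparable to $\delta_j$ times the angle at $p$.

Suppose $\sigma$ and $\sigma'$ differ only in the $j$-th digit. Then
$f(a_i,\sigma)=f(a_i,\sigma')$, since $\partial I\subset\Gamma_j$. We apply
Lemma~\ref{L:odd} to these common values and to the values of $f$ at $p$ and at
the points $z_i$ on the two sheets. There is a polygonal path of length at most
$C\delta_j/N$ that starts at $p$ and has the $z_i$ as its other vertices. The
element $\bigvee_i|f(z_i,\sigma)-f(p,\sigma)|$ is dominated by the sum of the
moduli of the increments of $f(\cdot,\sigma)$ along this path, so its norm is at
most $C\delta_j/N$. The same holds for $\sigma'$. Using \eqref{E:defect}, taking
expectations and applying Jensen's inequality, we get
\[\frac{\|f(p,\sigma)-f(p,\sigma')\|}{\delta_j}\le\frac CN
+CN\Bigl(N\delta_j^{-2}\int\bigl(\Delta(I,\gamma,\sigma)
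+\Delta(I,\gamma,\sigma')\bigr)\,d\gamma\Bigr)^{1/q}.\]
There are at most $M$ choices of $\sigma'$, and $\nu(S)$ is comparable to
$\delta_j^{Q-2}$. So averaging over $S$ gives, with $C_1=C_1(Q,q)$,
\[\beta(I,S)\le\frac{C_1}N+C_1\Bigl(N^{q+1}\delta_j^{-Q}
\int_S\!\int\Delta(I,\gamma,\sigma)\,d\gamma\,d\nu\Bigr)^{1/q}.\]

Let $N$ be the least power of $3$ with $N\ge\max(27,2C_1/t)$. Then $\beta(I,S)>t$
implies $\delta_j^Q\le Ct^{-2q-1}\int_S\int\Delta(I,\gamma,\sigma)\,d\gamma\,d\nu$,
and the lemma follows from \eqref{E:tele}.
\end{proof}

We call a shortcut of length $r$ \emph{$\eps$-active} if the values of $f$ at its
ends differ by more than $\eps r$. The assumption $2q+1<Q$ is used only in the
next lemma.

\begin{lem}\label{L:active}
For every $\eps>0$, the sum of $r^Q$ over the $\eps$-active shortcuts is finite.
\end{lem}

\begin{proof}
Choose $\kappa\in(0,1)$ with $(1+\kappa)(2q+1)<Q$. For $s\in\Z$ put
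$t_s:=\eps'3^{-s-\kappa|s|}$, where $\eps'\sum_{s\in\Z}3^{-\kappa|s|}=\eps/2$.

Consider a shortcut of length $r_l$ with ends $(p,\sigma)$ and $(p,\sigma')$. For
$j\ge k_l$ let $I_j$ be the central square of level $j$ with centre $p$, and let
$\bar f_j(\sigma)$ be the mean of $f(p,\cdot)$ over $[\sigma]_j$. Setting the
$j$-th digit equal to $\sigma_j$ carries the uniform distribution on
$[\sigma]_{j-1}$ to that on $[\sigma]_j$. Hence
\[\|\bar f_j(\sigma)-\bar f_{j-1}(\sigma)\|\le\delta_j\beta(I_j,[\sigma]_{j-1}).\]
Also $\bar f_j(\sigma)\to f(p,\sigma)$ and
$\bar f_{k_l-1}(\sigma)=\bar f_{k_l-1}(\sigma')$. So if the shortcut is
$\eps$-active, one of its ends, say $(p,\sigma)$, satisfies
$\sum_{j\ge k_l}\delta_j\beta(I_j,[\sigma]_{j-1})>\eps r_l/2$. It follows that for
some $j\ge k_l$, with $s$ defined by $\delta_j=3^sr_l$,
\[t_s<\beta(I_j,[\sigma]_{j-1})\le1.\]
A node determines $p$, hence $l$, and the digits of $\sigma$ before the $k_l$-th.
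So it arises in this way from at most $M^2$ shortcuts. By Lemma~\ref{L:carleson},
the sum in question is at most
\[C\sum_{s:\,t_s<1}3^{-sQ}t_s^{-2q-1}\log(2/t_s).\]
The range of $s$ is bounded below, and the series converges by the choice of
$\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:example}]
Let $X$ be the space from Example~\ref{X}. We already know that it is compact and
Ahlfors $Q$-regular. We show first that $f$ is differentiable almost everywhere
with respect to $\pi$. This includes the case $Y=\ell_1$, for which $q=1$.

Since $Y$ has the RNP, the derivative $G(x,\sigma)$ of $f(\cdot,\sigma)$ at $x$
exists almost everywhere in $\Omega$. It is bounded and strongly measurable, so
almost every $z\in X$ is a Lebesgue point of $G$. By Lemma~\ref{L:active} and the
Borel--Cantelli lemma, almost every $z$ also has the following property: for each
rational $\eps>0$, only finitely many $\eps$-active shortcuts have an end within
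$1/\eps$ times their length from $z$. Fix $z=(x,\sigma)$ with both properties,
and put $g:=f-G(z)\circ\pi$.

We claim that the oscillation of $g$ on the boxes $D_i(x)\times S$ that meet
$B(z,\delta_i)$ is $o(\delta_i)$. These boxes lie in $B(z,5\delta_i)$ and have
comparable measure. So the mean of $\|G-G(z)\|^3$ over each of them is at most
$\omega_i^3$, where $\omega_i\to0$. Fix $J\ge1$. Each cylinder $S'\subset S$ of
level $i+J$ contains a sequence $\sigma'$ for which the mean over
$D_i(x)\times\{\sigma'\}$ is at most $M^J\omega_i^3$. We apply Morrey's inequality
to the compositions of $g(\cdot,\sigma')$ with functionals of norm one, and then
use the moves \ref{M.b}. This shows that the oscillation of $g$ on
$D_i(x)\times S'$ is at most $C(M^J\omega_i+3^{-J})\delta_i$. Now $D_i(x)$ contains
a square of level $i$, so it meets every $\Gamma_j$ with $j>i$. Hence two of the
sets $D_i(x)\times S'$ intersect in $X$ if their cylinders differ in a single
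digit. The oscillation on $D_i(x)\times S$ is therefore at most
$C(J+1)(M^J\omega_i+3^{-J})\delta_i$. Letting $i\to\infty$ and then $J\to\infty$
proves the claim.

Let $\eps>0$ be rational and suppose $\delta_{i+1}/2\le d(z,z')<\delta_i/2$. Join
$z$ to $z'$ by a chain of cost less than $\delta_i/2$. By Lemma~\ref{L:boxes},
there is a sequence of at most $M^2$ boxes visited by the chain that leads from
$z$ to $z'$, in which consecutive boxes are joined by a move of the chain of type
\ref{M.c} or \ref{M.d}. Moves \ref{M.c} do not change $g$. Across a shortcut, $g$
and $f$ change by the same amount. If this amount exceeds $\eps\delta_i$, then
the length $r$ of the shortcut satisfies $\eps\delta_i<r<\delta_i$. The shortcut
is then $\eps$-active and has an end within $r/\eps$ from $z$, which is
impossible for large $i$. Thus
\[\|g(z')-g(z)\|\le M^2(\eps+o(1))\delta_i\le6M^2(\eps+o(1))\,d(z,z').\]
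So $\Lip_z(g)=0$, and $X$ is a $Y$-LDS with the single chart $(X,\pi)$.

To prove pure PI unrectifiability, consider the functions
\[F_l(x,\sigma):=3^{-m_l}\dist(x,\Gamma_{k_l})\,\1_{\{\sigma_{k_l}=1\}}.\]
In a move \ref{M.a} or \ref{M.b}, $F_l$ changes by at most $2\cdot3^{-m_l}$ times
the cost, since $\dist(x,\Gamma_{k_l})\le2\delta_{k_l}$. It does not change in a
move \ref{M.c}. A shortcut of length $r_l$ can change only $F_l$. It changes it by
$r_l/2$ if the $k_l$-th digit equals $1$ at exactly one end, and not at all
otherwise. As $\sum_l3^{-2Qm_l}<\infty$, the map $F:=(F_l)_{l\ge1}$ is Lipschitz
from $X$ to the reflexive space $\ell_{2Q}$.

Let $T_l$ be the set of $(x,\sigma)$ such that $x$ lies in a square of level
$k_l+m_l$ with centre in $P_l$, and $\sigma_j=1$ for $k_l<j\le k_l+m_l$. Its
measure is comparable to $3^{-m_lQ}$, and so to $1/l$. Up to a null set, $T_l$ is
determined by the ternary digits of $x$ and the digits of $\sigma$ in the places
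$k_l-1,\dots,k_l+m_l$. So the sets $T_l$ are independent, and almost every $z$
belongs to infinitely many of them. If $z\in T_l$, the ball $B(z,3r_l)$ contains
both ends of a shortcut across which $F$ changes by $r_l/2$ while $\pi$ does not
change. Hence $F$ is almost nowhere differentiable with respect to $\pi$.

Finally, let $E$ be a PI piece, embedded into a PI space by $\iota$.
Banach-valued Lipschitz maps on doubling subsets of a metric space have Lipschitz
extensions \cite{LN}, so $F\circ\iota^{-1}$ extends to the PI space. The extension
is differentiable almost everywhere by \cite{CK}. Thus at almost every point of
$E$, the map $F|_E$ agrees to first order with a linear function of finitely many
members of a fixed countable family of real Lipschitz functions on $E$. These
functions extend to $X$ and are almost everywhere differentiable with respect to
$\pi$. Together with Lemma~\ref{L:known}\ref{K.por}, this shows that $F$ is
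differentiable with respect to $\pi$ almost everywhere in $E$. Hence $\mu(E)=0$.
\end{proof}

\end{document}
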